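\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ad}{ad}

\title{Estimation of Many Noncommuting Observables\\ with Limited Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $m$ bounded observables and an unknown quantum state of arbitrary dimension, we ask how many copies of the state are needed to estimate every expectation to accuracy $\eps$ when at most $k$ copies can be measured jointly. For $k\le 1/(\eps^2\log m)$, the answer is $(1+m/k)/\eps^2$ up to powers of $\log m$. The same formula holds up to a factor $m^{o(1)}$ for all $k=o(\log(m)/\eps^2)$. The upper bound comes from a two-stage estimator. The first stage produces a pilot state. The second stage weakly measures the difference between the data and complex conjugate copies of the pilot. The estimator is exactly unbiased whatever the pilot, and measurement disturbance enters its variance only through a product with the first-stage error. On $k$ copies its total variance is $O(m/k+m^2/k^2)$, which is optimal among unbiased estimators up to a universal constant.

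\medskip
\noindent\textbf{Keywords:} Shadow tomography; Collective measurements; Unbiased estimation; Sample splitting.

\noindent\textbf{MSC codes:} 81P50, 62C20, 68Q12
\end{abstract}

\section{Introduction}

One sample from a classical distribution can be used to estimate the means of many random variables. A copy of a quantum state cannot be reused in this way, because measuring one observable disturbs those that do not commute with it. Shadow tomography \citep{A18} is the problem of estimating $m$ given expectations to accuracy $\eps$ from as few copies as possible. Since the dimension of a quantum system grows exponentially with its size, bounds that do not depend on the dimension are of particular interest.

The answer depends on how many copies can be measured together. If they are measured one at a time, then about $m/\eps^2$ copies are necessary \citep{CCHL21}, so treating each observable separately is essentially optimal. If joint measurements are unrestricted, then $O(\log^2(m)/\eps^2)$ copies suffice \citep{GPSTW26,JHL26}. Entangling many copies is expensive, and it is natural to ask what can be done with measurements on at most $k$ copies. The corresponding tradeoff has been studied for full state tomography, where the saving is $\sqrt{k}$ \citep{CLL24}, and for Pauli observables \citep{CGY24}. To our knowledge it has remained open for general observables.

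In this paper we determine this tradeoff. Write $N(m,k,\eps)$ for the number of copies required in the worst case over the dimension, the observables and the state. We show that, for $k\le\eps^{-2}$,
\begin{equation}\label{eq:main}
\frac{c}{\eps^2}\left(1+\frac{m}{k}\cdot\frac{e^{-26\eps\sqrt{k\log m}}}{\log^2 m}\right)\le N(m,k,\eps)\le\frac{C\log m}{\eps^2}\left(1+\frac{m\log^4(2k)}{k}\right),
\end{equation}
and that the lower bound holds for every $k$. Thus, joint measurement of $k$ copies saves a factor of about $k$ for every list of observables. For some lists, it cannot save polynomially more until $k$ is of order $\log(m)/\eps^2$, the batch size at which the polylogarithmic protocols become available.

The upper bound rests on a two-stage estimator that acts on one batch of $k$ copies. Half of the batch is used to produce a classical description of a pilot state. We then prepare copies of the complex conjugate of the pilot and couple them, with the opposite sign, to the probes that measure the other half. The disturbance that the probes cause in the real copies is reproduced in the artificial ones and cancels from the readings, up to a term proportional to the error of the pilot. An explicit adjustment of the couplings removes the bias. As a result, $k$ copies give unbiased estimates of nearly $k$ observables, each with variance $O(1/k)$.

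These results add to two lines of work. The first concerns shadow tomography with restricted measurements. The sequential weak measurements of \citet{S25} and \citet{COPW26} need at least of order $\sqrt m/\eps^2$ copies in a batch. The protocols of \citet{GPSTW26} and \citet{JHL26} measure at least of order $\log(m)/\eps^2$ copies at a time. None of these applies when $k$ is below $\eps^{-2}$, and we know of no earlier dimension-free bound that improves on the single-copy rate in that range. On the side of lower bounds, \citet{CGZ26} show that the saving is at most of order $k$ once $\eps$ is below an instance-dependent threshold. \citet{L26}, using a construction of \citet{NTGK25}, shows that polylogarithmic sample size at constant accuracy requires $k=\Omega(\log m)$. Our lower bound covers all $k$ and $\eps$ with one list of observables. It raises the required batch size to the optimal order $\log(m)/\eps^2$ whenever $m$ is polynomially larger than $\eps^{-2}$.

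The second line of work concerns the variance of unbiased estimators. For a fixed list and a growing number of copies, noncommutativity costs at most a factor of two; see \citet{TAD20} and the discussion in \citet{GPSTW26}. This asymptotic statement does not say how many copies are needed before the cost becomes bounded. Classical shadows \citep{HKP20} and the estimator of \citet{PSW25} are unbiased in finite samples, but their variance bounds depend on the dimension. We show that the optimal dimension-free total variance is of exact order $m/k+m^2/k^2$. The cost is therefore bounded precisely when $k$ is at least of order $m$.

Several ingredients of our construction have earlier sources. Gaussian probes go back to \citet{AK65}. An auxiliary system with reversed commutators is used for Gaussian states by \citet{H82} and \citet{TC12}. Conjugate copies appear in \citet{KWM24}, and a learned reference state is measured together with the data in \citet{KGKB25}. Inverting a known channel to remove bias is the device of \citet{HKP20}. Our first stage uses the pretty good measurement \citep{BK02,MLW25} and a minimax argument \citep{HW12}, as do \citet{GPSTW26} and \citet{JHL26}. The hard instance adapts the random observables of \citet{CCHL21}. Finally, a plug-in estimate corrected on a hold-out sample, with a remainder that is a product of two errors, is the pattern of doubly robust estimation \citep{RRZ94,CCD18}.

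Section 2 sets up the problem and defines the estimators. Section 3 studies their variance. Section 4 treats $k$-copy protocols and states the two bounds in \eqref{eq:main}, and Section 5 concludes. All proofs are in the supplement.

\section{The formal framework, unbiasedness and the estimators}

A state is a positive semidefinite matrix of unit trace, and a measurement is a positive operator-valued measure (POVM). We write $\|\cdot\|$ for the operator norm and $\bar B$ for the entrywise complex conjugate of $B$ in a fixed basis. The letters $c$ and $C$ denote positive universal constants whose values may change between appearances. The following assumption is maintained throughout.

\begin{assumption}\label{as:data}
\leavevmode
\begin{itemize}
\item[(i)] (Observables) $O_1,\ldots,O_m$ are known Hermitian matrices on $\Cx^d$ with $\|O_j\|\le1$.
\item[(ii)] (Data) The data are independent copies of an unknown state $\rho$ on $\Cx^d$.
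\end{itemize}
\end{assumption}

The parameters of interest are $\theta_j=\tr(\rho O_j)$. The dimension $d$ is finite but otherwise unrestricted. An estimator is \emph{unbiased} if its $j$th coordinate has mean $\theta_j$ for every $j$ and every $\rho$.

Consider one batch of $k\ge64$ copies, and set
\[
n=\lfloor k/2\rfloor,\qquad g=\min\{m,\lfloor n/32\rfloor\},\qquad q=\lceil m/g\rceil .
\]
Divide the observables into $q$ groups of size at most $g$. We first describe how one group is measured on $n$ copies of $\rho$, given a known state $\sigma$. To simplify notation, label the members of the group $1,\ldots,g$, adding zero matrices if the group is smaller.

Define Hermitian matrices $F_j$ and linear maps $\mathcal D_j$ recursively by
\begin{equation}\label{eq:F}
F_j=\mathcal D_{j-1}^{-1}\cdots\mathcal D_1^{-1}(O_j),\qquad
\mathcal D_j=\exp\Big(-\frac{\ad_{F_j}^2}{2n}\Big),
\end{equation}
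where $\ad_F(B)=FB-BF$ and $F_1=O_1$. For $z\in\R^g$, let
\[
U_z=e^{-\im z_gF_g}\cdots e^{-\im z_1F_1},\qquad W_z=U_z^{\otimes n}\otimes\bar U_z^{\otimes n}.
\]
The \emph{second-stage measurement} has three steps.
\begin{enumerate}
\item Append $n$ copies of $\bar\sigma$ to the data, giving $\rho^{\otimes n}\otimes\bar\sigma^{\otimes n}$. Prepare a probe in $L^2(\R^g)$ with wave function $\varphi(z)\propto e^{-n|z|^2/4}$.
\item Apply the unitary $W_z$, controlled by the probe variable $z$.
\item Measure the commuting probe observables $\im\,\partial/\partial z_j$. Call the outcomes $X_1,\ldots,X_g$.
\end{enumerate}

The next theorem gives the moments of the outcomes. For a multi-index $\alpha\in\{0,1,2,\ldots\}^g$, put $w_\alpha=4(16/n)^{|\alpha|}/\alpha!$.

\begin{thm}\label{thm:id}
There are Hermitian matrices $B_{j,\alpha}$ with $\|B_{j,\alpha}\|\le1$, depending only on $n$ and the observables in the group, such that the following hold for all states $\rho$ and $\sigma$.
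\begin{itemize}
\item[(i)] $\E[X_j/n]=\tr\big((\rho-\sigma)O_j\big)$.
\item[(ii)] $\displaystyle\Var(X_j/n)\le\frac9n+\sum_{\alpha\ne0}w_\alpha\big[\tr\big((\rho-\sigma)B_{j,\alpha}\big)\big]^2$.
\end{itemize}
Moreover, $\sum_{|\alpha|>R}w_\alpha\le 2^{-R}\cdot128g/n$ for every integer $R\ge0$.
\end{thm}

\paragraph{Remarks:}
\begin{itemize}
\item[1.] The map $\mathcal D_j$ is the average disturbance caused by the $j$th probe. Recursion \eqref{eq:F} compensates for it in advance, which gives part (i).
\item[2.] The conjugate copies are responsible for part (ii). Without them the sum would contain $\rho$ in place of $\rho-\sigma$, and the bound would be of order $g/n$ rather than $1/n$.
\end{itemize}

We now define the estimator. In the first stage, $n$ copies are measured to produce a pilot state $\hat\sigma$. Independently, one of the $q$ groups, $G$, is drawn uniformly at random. In the second stage, this group is measured on $n$ further copies with $\sigma=\hat\sigma$. The output is
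\begin{equation}\label{eq:est}
\hat\theta_j=\tr(\hat\sigma O_j)+q\,\mathbf 1\{j\in G\}\,X_j/n,\qquad j=1,\ldots,m.
\end{equation}

\section{Finite-sample properties of the estimators}

\subsection{Estimators based on a general first stage}

The error of the pilot is measured by the seminorms
\begin{equation}\label{eq:norm}
|\Delta|_j^2=\frac{n}{320m}\Big((q-1)[\tr(\Delta O_j)]^2+q\sum_{\alpha\ne0}w_\alpha[\tr(\Delta B_{j,\alpha})]^2\Big),
\end{equation}
where the matrices $B_{j,\alpha}$ belong to the group that contains $j$. Because $q-1\le64m/n$ and $qg\le2m$, the coefficients of the squared traces in \eqref{eq:norm} sum to at most one.

\begin{thm}\label{thm:general}
For every first-stage measurement, the estimator \eqref{eq:est} is unbiased and
\[
\Var(\hat\theta_j)\le\frac9n+\frac{576m}{n^2}+\frac{320m}{n}\,\E|\rho-\hat\sigma|_j^2,\qquad j=1,\ldots,m.
\]
\end{thm}

The pilot need not be close to $\rho$ in trace norm, which would require a sample size that grows with $d$. It only has to predict a fixed, weighted family of expectations.

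\subsection{Estimators based on first-stage pretty good measurements}

We consider two pilots. The first controls the average of the errors $|\rho-\hat\sigma|_j^2$ over $j$. The second controls each of them, at the price of logarithmic factors.

\begin{thm}\label{thm:var}
For all $m,k\ge1$ and every list of observables, the following hold.
\begin{itemize}
\item[(a)] There is an unbiased estimator on $k$ copies such that, for every $\rho$,
\[
\sum_{j=1}^m\Var(\hat\theta_j)\le C\Big(\frac mk+\frac{m^2}{k^2}\Big).
\]
\item[(b)] There is an unbiased estimator on $k$ copies such that, for every $\rho$,
\[
\max_{j\le m}\Var(\hat\theta_j)\le C\Big(\frac1k+\frac{m\log^4(2mk)}{k^2}\Big).
\]
\end{itemize}
\end{thm}

A Fisher information argument in the style of \citet{GM00} shows that part (a) cannot be improved.

\begin{thm}\label{thm:varlow}
Let $O_1,\ldots,O_m$ be pairwise anticommuting, traceless Hermitian unitaries. At $\rho=I/d$, every unbiased estimator on $k$ copies satisfies
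\[
\sum_{j=1}^m\Var(\hat\theta_j)\ge\max\Big\{\frac mk,\frac{m^2}{k^2}\Big\}.
\]
\end{thm}

\section{Simultaneous estimation based on $k$-copy measurements}

A \emph{$k$-copy protocol} makes a sequence of measurements, each on at most $k$ fresh copies. Each measurement may depend on the earlier outcomes, but only classical information passes from one to the next. Its cost is the largest number of copies that it uses in any run. We define $N(m,k,\eps)$ as the least $N$ such that, for every $d$ and every list of $m$ observables, some $k$-copy protocol of cost at most $N$ satisfies $\P(\max_j|\hat\theta_j-\theta_j|\le\eps)\ge2/3$ for all $\rho$.

One batch cannot reach an accuracy better than order $k^{-1/2}$. Since our estimator is unbiased, however, its accuracy can be improved without limit by averaging over batches. Let $\kappa=\min\{k,\lfloor\eps^{-2}\rfloor\}$.

\paragraph{Estimation procedure}
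\begin{enumerate}
\item Divide the observables into as few sublists as possible, each of size at most $\lceil\kappa/\log^4(2\kappa)\rceil$.
\item For each sublist, apply the estimator of Theorem \ref{thm:var}(b) to $\lceil C_0/(\kappa\eps^2)\rceil$ independent batches of $\kappa$ copies and average the results. Here $C_0$ is a large universal constant.
\item Repeat step 2 independently $T$ times, where $T$ is the least odd integer exceeding $8\log(2m/\delta)$. Report the coordinatewise median.
\end{enumerate}

\begin{thm}\label{thm:upper}
Let $\eps,\delta\in(0,1)$. The procedure is a $k$-copy protocol of cost at most
\[
\frac{C}{\eps^2}\Big(1+\frac{m\log^4(2\kappa)}{\kappa}\Big)\log\frac{2m}{\delta},
\]
and its output satisfies $\P(\max_j|\hat\theta_j-\theta_j|\le\eps)\ge1-\delta$ for every $\rho$.
\end{thm}

The lower bound holds even if the protocol only has to succeed on each coordinate separately.

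\begin{thm}\label{thm:lower}
For every $m\ge2$ there is a list of $m$ observables with the following property. Let $k\ge1$ and $0<\eps\le1/6$. If a $k$-copy protocol of cost $N$ satisfies
\begin{equation}\label{eq:each}
\P(|\hat\theta_j-\theta_j|\le\eps)\ge2/3\quad\text{for every $\rho$ and every $j$},
\end{equation}
then
\[
N\ge\frac{c}{\eps^2}\left(1+\frac{m}{k}\cdot\frac{e^{-26\eps\sqrt{k\log m}}}{\log^2m}\right).
\]
\end{thm}

\begin{cor}\label{cor}
Fix $\gamma\in(0,1)$. There are constants $c_\gamma>0$ and $m_\gamma$ such that the following hold for the list in Theorem \ref{thm:lower} when $m\ge m_\gamma$ and $\eps\le1/6$.
\begin{itemize}
\item[(a)] If $\eps^{-2}\le m^{1-\gamma}$, every $k$-copy protocol that satisfies \eqref{eq:each} at cost at most $m^{\gamma/2}/\eps^2$ has $k\ge c_\gamma\log(m)/\eps^2$.
\item[(b)] If $N\le m^{1-\gamma}$, every joint measurement of $N$ copies that satisfies \eqref{eq:each} has $\eps^2\ge c_\gamma\log(m)/N$.
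\end{itemize}
\end{cor}

\paragraph{Remarks:}
\begin{itemize}
\item[1.] Theorems \ref{thm:upper} and \ref{thm:lower} give \eqref{eq:main}. They agree up to a power of $\log m$ when $k\le1/(\eps^2\log m)$, and up to $m^{o(1)}$ when $k=o(\log(m)/\eps^2)$. The upper bound uses no adaptivity between batches, whereas the lower bound allows it.
\item[2.] A cost of $O(\log^2(m)/\eps^2)$ can be attained with batches of size $O(\log(m)/\eps^2)$; see \citet{GPSTW26}, \citet{JHL26} and Table 2 of \citet{L26}. Corollary \ref{cor}(a) shows that this batch size is optimal up to a constant.
\item[3.] For commuting observables, \eqref{eq:each} is attainable with $\eps=O(N^{-1/2})$ however large $m$ is. By Theorem \ref{thm:var}(b), this remains true for arbitrary observables if $m\le N/\log^4(2N)$. By Corollary \ref{cor}(b), it fails once $m$ is polynomially larger than $N$. That it must fail for sufficiently long lists can also be read from the lower bounds for classical shadows in \citet{GPS24}. Our results place the transition at $m=N^{1+o(1)}$.
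\end{itemize}

\section{Conclusion}

We have shown that joint measurement of $k$ copies reduces the dimension-free cost of shadow tomography by a factor of about $k$, and that this is essentially the whole gain for $k=o(\log(m)/\eps^2)$. The underlying estimator attains the optimal order of total variance among unbiased estimators for all $m$ and $k$.

Some questions remain. The logarithmic factors in \eqref{eq:main} do not match. In the window $1/\log m\ll k\eps^2\ll\log m$, we determine the cost only up to $m^{o(1)}$. Our first stage is not computationally efficient. Finally, our results do not decide whether unrestricted joint measurements can attain the classical cost $\log(m)/\eps^2$.

\newpage
\appendix
\begin{center}
{\Large Supplement to ``Estimation of Many Noncommuting Observables with Limited Entanglement''}
\end{center}

Section \ref{s:not} lists notation and the results that we quote. Sections \ref{s:id}--\ref{s:low} prove the statements in the main text. Section \ref{s:lem} contains the technical lemmas.

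\section{Notation and quoted results}\label{s:not}

We write $B^{(t)}$ for $B$ acting on the $t$th tensor factor, and $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

Let $M$ be a POVM on a space of finite dimension $p$, and let $P_0$ be the law of its outcome $x$ under the state $I/p$. By the Radon--Nikodym theorem, $M(dx)=p\,\omega_x\,P_0(dx)$ for some states $\omega_x$. We call $\omega_x$ the \emph{outcome state}. It satisfies $\E_0\,\omega_x=I/p$, and under a state $\Lambda/p$ the outcome has density $\tr(\omega_x\Lambda)$ with respect to $P_0$.

We use four results from the literature.
\begin{itemize}
\item[(R1)] \citep{GPSTW26,JHL26} Let $\eta,\delta\in(0,1)$. For any $J\ge2$ Hermitian matrices of norm at most one, in any finite dimension, some measurement on at most $C\eta^{-2}\log(J)\log(J/\delta)$ copies estimates all $J$ expectations within $\eta$ with probability at least $1-\delta$, for every state.
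\item[(R2)] \citep[Theorem 1.3]{T12} If $Y_j$ are independent, mean-zero Hermitian $p\times p$ matrices with $\|Y_j\|\le|v_j|$ and $\sum_jv_j^2=1$, then $\P(\|\sum_jY_j\|\ge u)\le2p\,e^{-u^2/8}$.
\item[(R3)] \citep{MM13} Let $f$ be a real function of finitely many independent Haar unitaries of size $D$ that is $L$-Lipschitz for the $\ell_2$ sum of the Hilbert--Schmidt distances. Then $\P(f\ge\E f+u)\le e^{-cDu^2/L^2}$.
\item[(R4)] \citep{B70} If $f(y)=\sum_Sa_S\prod_{t\in S}y_t$ and $y$ is uniform on $\{\pm1\}^K$, then $(\E f^4)^{1/2}\le\sum_S3^{|S|}a_S^2$.
\end{itemize}

\section{The proof of Theorems \ref{thm:id} and \ref{thm:general}}\label{s:id}

\paragraph{The couplings.}
We first show by induction that $\|F_j\|\le2$. Suppose that this holds for all $l<j$. Then $\ad_{F_l}$ has norm at most $4$ as a map on matrices with the operator norm, so $\mathcal D_l^{-1}=\exp(\ad_{F_l}^2/(2n))$ has norm at most $e^{8/n}$. Hence $\|F_j\|\le e^{8g/n}\le e^{1/4}\le2$. These maps preserve Hermitian matrices, so $F_j$ is Hermitian.

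Write $\partial_j=\partial/\partial z_j$. Differentiating the product that defines $U_z$ gives
\begin{equation}\label{eq:A}
A_j(z):=\im\,U_z^\dagger\partial_jU_z=e^{\im z_1\ad_{F_1}}\cdots e^{\im z_{j-1}\ad_{F_{j-1}}}(F_j).
\end{equation}
Each exponential in \eqref{eq:A} is a unitary conjugation. Thus $A_j(z)$ is Hermitian, and
\begin{equation}\label{eq:der}
\|\partial^\alpha A_j(z)\|\le2\cdot4^{|\alpha|}\quad\text{for all $\alpha$ and $z$}.
\end{equation}
Let $\E_z$ denote integration against $\varphi(z)^2$, which is the $N(0,I/n)$ density. The coordinates of $z$ are independent and $\E_ze^{\im z_l\ad_{F_l}}=\mathcal D_l$. By \eqref{eq:F},
\begin{equation}\label{eq:EA}
\E_zA_j(z)=\mathcal D_1\cdots\mathcal D_{j-1}(F_j)=O_j.
\end{equation}

\paragraph{The moments of the outcome.}
Taking complex conjugates in \eqref{eq:A} gives $\im\,\bar U_z^\dagger\partial_j\bar U_z=-\bar A_j(z)$. Consequently,
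\[
H_j(z):=\im\,W_z^\dagger\partial_jW_z=\sum_{t=1}^nA_j(z)^{(t)}-\sum_{t=n+1}^{2n}\bar A_j(z)^{(t)}.
\]
Suppose first that the $2n$ registers start in a unit vector $v$. After the controlled unitary, the joint wave function is the Schwartz function $\psi(z)=\varphi(z)W_zv$. For any real $b$,
\[
(\im\partial_j-b)\psi(z)=\varphi(z)\,W_z\Big(-\frac{\im nz_j}{2}+H_j(z)-b\Big)v.
\]
The matrix $H_j(z)-b$ is Hermitian and the first term in the bracket is an imaginary scalar, so there is no cross term in the squared norm. Also $\E_zz_j=0$ and $\E_z(nz_j/2)^2=n/4$. We now average over a decomposition of $\Omega=\rho^{\otimes n}\otimes\bar\sigma^{\otimes n}$ into pure states and obtain
\begin{equation}\label{eq:mom}
\E X_j=\E_z\tr\big(\Omega H_j(z)\big),\qquad
\E(X_j-b)^2=\frac n4+\E_z\tr\big(\Omega(H_j(z)-b)^2\big).
\end{equation}

Put $h_j(z)=\tr((\rho-\sigma)A_j(z))$. Since $\tr(\bar\sigma\bar A)=\tr(\sigma A)$ for Hermitian $A$, we have $\tr(\Omega H_j(z))=nh_j(z)$. Together with \eqref{eq:EA} and \eqref{eq:mom}, this proves part (i) of Theorem \ref{thm:id}.

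For fixed $z$, the matrix $H_j(z)$ is a sum of $2n$ terms of norm at most $2$ that act on different factors of the product state $\Omega$. Its variance in $\Omega$ is therefore at most $8n$. Taking $b=n\E_zh_j$ in \eqref{eq:mom} yields
\[
\Var(X_j/n)\le\frac1{4n}+\frac8n+\Var_zh_j(z).
\]
All derivatives of $h_j$ are bounded. Parseval's identity in the Hermite basis and Gaussian integration by parts give
\[
\Var_zh_j(z)=\sum_{\alpha\ne0}\frac{(\E_z\partial^\alpha h_j)^2}{n^{|\alpha|}\alpha!}.
\]
Part (ii) follows with $B_{j,\alpha}=\E_z\partial^\alpha A_j(z)/(2\cdot4^{|\alpha|})$, which has norm at most one by \eqref{eq:der}. Finally, let $x=16g/n\le1/2$. The multinomial theorem gives $\sum_{|\alpha|=r}w_\alpha=4x^r/r!$, so $\sum_{|\alpha|>R}w_\alpha\le8x^{R+1}\le2^{-R}\cdot128g/n$. This proves Theorem \ref{thm:id}.

\paragraph{The two-stage estimator.}
Condition on $\hat\sigma$ and put $\Delta=\rho-\hat\sigma$. The second-stage copies are still in the state $\rho^{\otimes n}$, and $\P(j\in G)=1/q$. By Theorem \ref{thm:id}(i),
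\[
\E[\hat\theta_j\mid\hat\sigma]=\tr(\hat\sigma O_j)+\tr(\Delta O_j)=\theta_j.
\]
By Theorem \ref{thm:id}(ii) and \eqref{eq:norm},
\[
\Var(\hat\theta_j\mid\hat\sigma)=q\Var(X_j/n\mid\hat\sigma,\,j\in G)+(q-1)[\tr(\Delta O_j)]^2\le\frac{9q}n+\frac{320m}n|\Delta|_j^2.
\]
The conditional mean does not depend on $\hat\sigma$, so $\Var(\hat\theta_j)$ is the expectation of the conditional variance. Theorem \ref{thm:general} follows from $q\le1+64m/n$.\qed

\section{The proof of Theorems \ref{thm:var} and \ref{thm:varlow}}

\paragraph{Theorem \ref{thm:var}.}
If $k<64$, choose an index uniformly at random, measure the corresponding observable on one copy, and report $m$ times the outcome in that coordinate and zero elsewhere. This estimator is unbiased and each coordinate has variance at most $m$, which gives both parts. Assume now that $k\ge64$.

For part (a), observe that $m^{-1}\sum_j|\Delta|_j^2=\int[\tr(\Delta B)]^2\,\nu(dB)$ for a measure $\nu$ of mass at most one on Hermitian matrices of norm at most one. Lemma \ref{lem:pilot} provides a pilot with $\sum_j\E|\rho-\hat\sigma|_j^2\le3m/n$ for every $\rho$. Summing the bound in Theorem \ref{thm:general} over $j$ proves (a).

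For part (b), let $R=\lceil\log_2n\rceil$. Let $\mathcal B$ be the list of all $O_j$ and all $B_{j,\alpha}$ with $1\le|\alpha|\le R$. Its length $J$ satisfies $2\le J\le m(g+1)^R$, so $\log(Jn)\le C\log^2(2mk)$. By (R1) with $\delta=1/n$, a measurement on $n$ copies gives numbers $\hat e_B$ such that, with probability at least $1-1/n$,
\[
\max_{B\in\mathcal B}|\hat e_B-\tr(\rho B)|\le\eta:=C\log^2(2mk)/\sqrt n.
\]
(If $\eta\ge1$, take $\hat e_B=0$. By rounding and enlarging $C$, we may assume that these numbers take finitely many values.) Let $\hat\sigma$ be a state that minimizes $\max_{B\in\mathcal B}|\hat e_B-\tr(\hat\sigma B)|$. On the above event, $|\tr((\rho-\hat\sigma)B)|\le2\eta$ for all $B\in\mathcal B$.

Every squared trace in $|\rho-\hat\sigma|_j^2$ is at most $4$. By the last claim of Theorem \ref{thm:id}, the coefficients in \eqref{eq:norm} with $|\alpha|>R$ sum to at most $2^{-R}\le1/n$. Therefore
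\[
\E|\rho-\hat\sigma|_j^2\le4\eta^2+\frac4n+\frac4n\le\frac{C\log^4(2mk)}n
\]
for every $j$ and $\rho$. Theorem \ref{thm:general} gives (b).\qed

\paragraph{Theorem \ref{thm:varlow}.}
Let $\omega$ be the outcome state of the measurement, let $\E_0$ refer to $\rho=I/d$, and put $S_j=\sum_{t\le k}O_j^{(t)}$. Unbiasedness at the states $(I+uO_j)/d$ means that
\[
\E_0\big[\hat\theta_j\tr\big(\omega(I+uO_j)^{\otimes k}\big)\big]=u,\qquad|u|\le1.
\]
Both sides are polynomials in $u$. Hence $\E_0\hat\theta_j=0$ and $\E_0[\hat\theta_j\tr(\omega S_j)]=1$. By the Cauchy--Schwarz inequality, $\Var(\hat\theta_j)\ge1/\mathcal I_j$, where $\mathcal I_j=\E_0[\tr(\omega S_j)]^2$.

First, $\mathcal I_j\le\E_0\tr(\omega S_j^2)=\tr(S_j^2)/d^k=k$. Second, anticommutation gives $\|\sum_jv_jO_j\|=1$ for every unit vector $v\in\R^m$. Thus $\|\sum_jv_jS_j\|\le k$, so $\sum_j[\tr(\omega S_j)]^2\le k^2$ and $\sum_j\mathcal I_j\le k^2$. The first bound gives $\sum_j1/\mathcal I_j\ge m/k$, and the second gives $\sum_j1/\mathcal I_j\ge m^2/k^2$.\qed

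\section{Proof of Theorem \ref{thm:upper}}

A sublist has size $m'\le1+\kappa/\log^4(2\kappa)$, so $m'\log^4(2m'\kappa)\le C\kappa$. By Theorem \ref{thm:var}(b), one batch gives an unbiased estimate of each member with variance at most $C_1/\kappa$, where $C_1$ is universal. Take $C_0=4C_1$. By Chebyshev's inequality, each average in step 2 errs by more than $\eps$ with probability at most $1/4$. By Hoeffding's inequality, each median does so with probability at most $e^{-T/8}\le\delta/m$. A union bound gives the accuracy claim.

Since $\kappa\le\eps^{-2}$, one execution of step 2 uses at most $(C_0+1)/\eps^2$ copies per sublist. There are at most $1+m\log^4(2\kappa)/\kappa$ sublists, and $T\le C\log(2m/\delta)$. This gives the cost.\qed

\section{The proof of Theorem \ref{thm:lower} and Corollary \ref{cor}}\label{s:low}

\paragraph{The observables.}
Let $D=2m^2$, and let $Z$ be a traceless diagonal $D\times D$ matrix with diagonal entries $\pm1$. Fix a measurable map $V\mapsto[V]$ from the unitary group to a finite subset of itself such that $\|V-[V]\|\le m^{-2}$. Let $\mu$ be the law of $\lambda=([V_1],\ldots,[V_m])$, where the $V_j$ are independent Haar unitaries. It has finite support. For $\lambda$ in this support, put $E_j^\lambda=\lambda_jZ\lambda_j^\dagger$. With $a=3\eps\le1/2$, define the block diagonal matrices
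\begin{equation}\label{eq:hard}
O_j=\bigoplus_\lambda E_j^\lambda,\qquad
\rho_0=\bigoplus_\lambda\mu(\lambda)\frac ID,\qquad
\rho_j=\bigoplus_\lambda\mu(\lambda)\frac{I+aE_j^\lambda}D.
\end{equation}
The observables depend only on $m$. We have $\tr(\rho_0O_j)=0$ and $\tr(\rho_jO_j)=3\eps$. Under each of these states, different copies carry independent labels $\lambda$ with law $\mu$.

\paragraph{Reductions.}
Let $\P_j$ be the law of the transcript under $\rho_j$, and let $\mathcal A_j=\{|\hat\theta_j|\le\eps\}$. By \eqref{eq:each},
\begin{equation}\label{eq:test}
\P_0(\mathcal A_j)\ge2/3,\qquad\P_j(\mathcal A_j)\le1/3,\qquad j=1,\ldots,m.
\end{equation}
The states $\rho_0$ and $\rho_1$ commute, and the relative entropy of $\rho_1$ with respect to $\rho_0$ is at most $a^2$. Pinsker's inequality and \eqref{eq:test} give $N\ge c/\eps^2$.

It remains to prove the second term of the bound. This term decreases in $k$, and the protocol is also a $\min\{k,N\}$-copy protocol, so we may assume $k\le N$. Put $K=2k$ and $s=a\sqrt{K\log m}$, and note that $6s\le26\eps\sqrt{k\log m}$. If $k>m$ or $s>\log m$, the second term in the bracket is at most a constant and we are done. We therefore assume $K\le2m$ and $s\le\log m$.

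Merge consecutive measurements into rounds, ending a round as soon as it has used at least $k$ copies. Given the earlier outcomes, a round is a single POVM on $K$ copies, some of which may be ignored. After padding with trivial rounds, there are $T=\lceil N/k\rceil\le2N/k$ rounds.

\paragraph{The likelihood ratio.}
Fix $j$. Let $L_t$ be the likelihood ratio of $\P_j$ to $\P_0$ after $t$ rounds. It exists and is bounded because $\rho_j\le2\rho_0$. Let $\chi_{j,t}^2$ be the chi-square divergence of the law of round $t$ under $\rho_j$ from its law under $\rho_0$, given the past, and put $Q_j=\sum_{t\le T}\E_0\chi_{j,t}^2$.

Under $\P_0$, the sequence $L_t$ is a martingale with $L_0=1$, and its $t$th increment has conditional variance $L_{t-1}^2\chi_{j,t}^2$. Let $\tau$ be the first $t$ with $L_t\ge2$, or $T$ if there is none. Then
\[
\E_0(L_\tau-1)^2=\sum_{t\le T}\E_0\big[\mathbf 1\{t\le\tau\}L_{t-1}^2\chi_{j,t}^2\big]\le4Q_j.
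\]
If $L_T<3/4$, then $|L_\tau-1|\ge1/4$. Hence $\P_0(L_T<3/4)\le64Q_j$, and \eqref{eq:test} implies
\[
\frac13\ge\E_0[L_T\mathbf 1_{\mathcal A_j}]\ge\frac34\Big(\frac23-64Q_j\Big).
\]
Thus $Q_j\ge1/288$ for every $j$. We average over $j$ and apply Lemma \ref{lem:round} to each round, conditionally on the past, to get
\[
\frac1{288}\le T\cdot\frac{CK^2a^2e^{6s}\log^2m}m\le\frac{CNk\eps^2e^{6s}\log^2m}m.
\]
This proves Theorem \ref{thm:lower}.\qed

\paragraph{Corollary \ref{cor}.}
Let $c_\gamma=(\gamma/104)^2$, and suppose that $k\eps^2<c_\gamma\log m$, where $k=N$ in part (b). Then $e^{-26\eps\sqrt{k\log m}}\ge m^{-\gamma/4}$. In both parts, $k\le m^{1-\gamma}\log m$ for $m\ge3$. Theorem \ref{thm:lower} gives $N\eps^2\ge cm^{3\gamma/4}/\log^3m$. For large $m$, this contradicts $N\eps^2\le m^{\gamma/2}$ in part (a) and $N\eps^2<c_\gamma\log m$ in part (b).\qed

\section{Technical lemmas}\label{s:lem}

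The first lemma combines the inequality of \citet{MLW25} with the minimax argument used by \citet{GPSTW26}. We include the proof because we need the output to be a state.

\begin{lemma}\label{lem:pilot}
Let $\nu$ be a measure of mass at most one on Hermitian matrices of norm at most one, and let $\ell(\rho,\sigma)=\int[\tr((\rho-\sigma)B)]^2\nu(dB)$. There is a measurement on $n$ copies whose outcome is a state $\hat\sigma$ with $\E\,\ell(\rho,\hat\sigma)\le3/n$ for every $\rho$.
\end{lemma}

\begin{proof}
Let $\{\rho_x\}$ be a finite net of the set of states, with mesh $\beta=1/(4n(n+1))$ in trace norm. Given a prior $p$ on the net, put $S=\sum_xp_x\rho_x^{\otimes n}$ and $M_y=S^{-1/2}p_y\rho_y^{\otimes n}S^{-1/2}$. Inverses are taken on the support of $S$, and the POVM is completed arbitrarily on its kernel. If $x$ is drawn from $p$ and $y$ is the outcome, then $y$ also has law $p$.

Fix $B$. Put $f(x)=\tr(\rho_xB)$, $S_f=\sum_xp_xf(x)\rho_x^{\otimes n}$ and $H=n^{-1}\sum_tB^{(t)}$. Then
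\begin{align*}
\E f(x)f(y)=\|S^{-1/4}S_fS^{-1/4}\|_2^2&\ge2\tr(S_fH)-\|S^{1/4}HS^{1/4}\|_2^2\\
&\ge2\tr(S_fH)-\tr(SH^2),
\end{align*}
where the last step is the Cauchy--Schwarz inequality. Therefore
\[
\E(f(x)-f(y))^2\le2\sum_xp_x\tr\big(\rho_x^{\otimes n}(H-f(x))^2\big)\le2/n.
\]
The measurement does not depend on $B$, so $\E\,\ell(\rho_x,\rho_y)\le2/n$.

The risk is bilinear in the prior and in the POVM with outcomes in the net, and both range over compact convex sets. By the minimax theorem, one POVM has risk at most $2/n$ at every point of the net. Finally, $0\le\ell\le4$, the function $\ell$ is $4$-Lipschitz in $\rho$, and $\|\rho^{\otimes n}-\rho_x^{\otimes n}\|_1\le n\|\rho-\rho_x\|_1$. Passing from the net to an arbitrary state therefore adds at most $4(n+1)\beta=1/n$ to the risk.
\end{proof}

The remaining lemmas concern the construction \eqref{eq:hard}. Let $\boldsymbol\lambda=(\lambda^1,\ldots,\lambda^K)$ be independent labels with law $\mu$. For $f:\{\pm1\}^K\to\R$, let $f(E_j)$ be the matrix on $(\Cx^D)^{\otimes K}$ obtained by applying $f$ to the commuting matrices $(E_j^{\lambda^t})^{(t)}$, $t\le K$. Means of $f$ refer to the uniform law on $\{\pm1\}^K$. Since $Z$ is traceless, $\tr(f(E_j))/D^K=\E f$.

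\begin{lemma}\label{lem:rand}
If $K\le2m$ and $\E f=0$, then
\[
\E_{\boldsymbol\lambda}\sup_\omega\sum_{j=1}^m\big[\tr(\omega f(E_j))\big]^2\le CK\log(m)\,\|f\|_\infty^2,
\]
where the supremum is over all states on $(\Cx^D)^{\otimes K}$.
\end{lemma}

\begin{proof}
Assume $\|f\|_\infty=1$. The supremum equals $\sup_v\|\sum_jv_jf(E_j)\|^2$, where $v$ ranges over the unit vectors of $\R^m$. Write $\lambda_j^t=[V_{j,t}]$ with independent Haar unitaries $V_{j,t}$, and let
\[
Y_j=\Big(\bigotimes_tV_{j,t}\Big)f(Z^{(1)},\ldots,Z^{(K)})\Big(\bigotimes_tV_{j,t}\Big)^\dagger .
\]
Then $\|f(E_j)-Y_j\|\le2K/m^2\le4/m$. Replacing $f(E_j)$ by $Y_j$ thus changes the norm of the sum by at most $4$, and it suffices to bound $\E\sup_v\Phi_v^2$, where $\Phi_v=\|\sum_jv_jY_j\|$.

The $Y_j$ are independent and have norm at most one. Averaging over the unitaries one tensor factor at a time gives $\E Y_j=(\E f)I=0$. By (R2) with $p=D^K$, we have $\E\Phi_v\le C\sqrt{K\log m}$ for each $v$.

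Replacing the $V_{j,t}$ by $V_{j,t}'$ changes $\Phi_v$ by at most
\[
2\sum_{j,t}|v_j|\,\|V_{j,t}-V_{j,t}'\|\le2\sqrt K\Big(\sum_{j,t}\|V_{j,t}-V_{j,t}'\|_2^2\Big)^{1/2}.
\]
Because $D/K\ge m$, (R3) gives $\P(\Phi_v\ge\E\Phi_v+u)\le e^{-cmu^2}$. The unit sphere has a $1/2$-net of size at most $5^m$, and $\sup_v\Phi_v$ is at most twice the maximum over this net. Hence
\[
\P\Big(\sup_v\Phi_v\ge2C\sqrt{K\log m}+2u\Big)\le5^me^{-cmu^2}.
\]
Integrating over $u$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose that $K\le2m$, $a\le1/2$ and $s=a\sqrt{K\log m}\le\log m$. For a POVM on $K$ copies, let $\chi_j^2$ be the chi-square divergence of its outcome law under $\rho_j^{\otimes K}$ from its outcome law under $\rho_0^{\otimes K}$. Then
\[
\sum_{j=1}^m\chi_j^2\le CK^2a^2e^{6s}\log^2m.
\]
\end{lemma}

\begin{proof}
The states are block diagonal. The measurement can therefore be simulated by reading the labels $\boldsymbol\lambda$ and then applying a POVM on $(\Cx^D)^{\otimes K}$ that depends on them. Including the labels in the outcome can only increase $\chi_j^2$. Let $\omega$ be the outcome state of the second POVM, and let $r(y)=\prod_{t\le K}(1+ay_t)-1$. Then
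\[
\chi_j^2\le\E_0\big[\tr(\omega\,r(E_j))\big]^2,\qquad\E_0[\omega\mid\boldsymbol\lambda]=I/D^K.
\]
Let $\mathcal G=\{y:|\sum_ty_t|\le2\sqrt{K\log m}\}$. Since $\E r=0$, we can write $r=f_1+f_2$ with
\[
f_1=r\mathbf 1_{\mathcal G}-\E[r\mathbf 1_{\mathcal G}],\qquad
f_2=r\mathbf 1_{\mathcal G^c}-\E[r\mathbf 1_{\mathcal G^c}].
\]

We begin with $f_1$. We have $|\log(1+u)-u|\le u^2$ for $|u|\le1/2$, and $Ka^2=s^2/\log m\le s$. On $\mathcal G$, it follows that $|\log(1+r)|\le2s+Ka^2\le3s$. Hence $\|f_1\|_\infty\le6se^{3s}$, and Lemma \ref{lem:rand} gives
\begin{equation}\label{eq:f1}
\sum_j\E_0\big[\tr(\omega f_1(E_j))\big]^2\le CK\log(m)\,s^2e^{6s}=CK^2a^2e^{6s}\log^2m.
\end{equation}

Turning to $f_2$, Hoeffding's inequality gives $\P(\mathcal G^c)\le2/m^2$. By (R4),
\[
(\E r^4)^{1/2}\le(1+3a^2)^K-1\le3Ka^2e^{3s}.
\]
For each $j$, we then have
\begin{equation}\label{eq:f2}
\E_0\big[\tr(\omega f_2(E_j))\big]^2\le\E_0\tr\big(\omega f_2(E_j)^2\big)=\E f_2^2\le\E[r^2\mathbf 1_{\mathcal G^c}]\le\frac{5Ka^2e^{3s}}m,
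\end{equation}
where the last step is the Cauchy--Schwarz inequality. Summing \eqref{eq:f2} over $j$ and combining it with \eqref{eq:f1} proves the lemma.
\end{proof}

\end{document}
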